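\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\n}{{\mathcal N}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ot}{\overline{\otimes}}

\begin{document}

\title[Walsh and Vilenkin expansions]
{Divergence of operator-valued Walsh and Vilenkin expansions below $L_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact range of the Carleson--Hunt theorem for operator-valued Walsh series. In the first part we show that it fails on every rearrangement invariant space not contained in $L_2$. For every Vilenkin system and every integrable profile with infinite second moment, we construct a positive operator-valued function, dominated in distribution by that profile, whose partial sums are unbounded on every non-zero projection, already along a fixed lacunary sequence. In the second part we show that this is optimal. Walsh series of $L_2$ functions converge bilaterally almost uniformly, and for $1<p<2$ the largest possible growth of the $n$-th partial sum of an $L_p$ function is $(\log n)^{1/p-1/2}$, up to a power of $\log\log n$.
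\end{abstract}

\maketitle

\section{Introduction}
This paper belongs to the theory of pointwise convergence in noncommutative harmonic analysis. In a von Neumann algebra, almost everywhere convergence is replaced by Lance's almost uniform convergence \cite{Lan} and by its two-sided version, bilateral almost uniform (b.a.u.) convergence. The maximal inequalities of Cuculescu \cite{Cuc}, Junge \cite{J}, Junge and Xu \cite{JX} and Mei \cite{M} extended the martingale, ergodic and differentiation theorems to this setting. They have since been applied to summation methods on quantum tori by Chen, Xu and Yin \cite{CXY}, and on group algebras by Hong, Wang and Wang \cite{HWW}. For operator-valued Hermite expansions on the line, B.~Xu \cite{X} proved that the Bochner--Riesz means of order $\alpha>\frac13|\frac12-\frac1p|$ of an $L_p$ function converge b.a.u., for $1<p<\infty$.

Behind these results lies the question of order zero: do the partial sums themselves converge? For scalar Fourier series this is the theorem of Carleson \cite{Ca} and Hunt \cite{Hu}, which Muckenhoupt \cite{Mu} transferred to Hermite series. One-sided almost uniform convergence cannot be expected for $p<2$, since Hong and Ricard \cite{HR} showed that it fails there even for martingales. The bilateral notion is much more robust. Martingales, ergodic averages and Fej\'er means all converge b.a.u. down to $L_1$, as in the classical theory. It is therefore natural to expect a bilateral Carleson--Hunt theorem for all $p>1$.

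Our purpose is to settle this question for the Walsh system, the standard model for Carleson's theorem. The expectation turns out to be false, and the threshold is exactly $L_2$.

Let us recall the classical facts. Denote by $S_nf$ the $n$-th partial sum of the Walsh--Paley series of $f$. Billard \cite{Bi} and Sj\"olin \cite{Sj} proved that for $f\in L_p(0,1)$ with $p>1$,
\begin{equation}\label{classical}
S_nf\rightarrow f\ \mbox{a.e.}\ \mbox{as}\ n\rightarrow\infty,
\end{equation}
and Gosselin \cite{Go} extended this to bounded Vilenkin systems. Along a lacunary sequence of indices, \eqref{classical} holds in spaces only slightly smaller than $L\log\log L$, see Do and Lacey \cite{DL}.

Now let $(\M,\tau)$ be a semifinite von Neumann algebra, let $G$ be the dyadic group and put $\n=L_\infty(G)\ot\M$. By a theorem of Hyt\"onen and Lacey \cite{HL}, for $f\in L_p(\n)$ with $1<p<\infty$,
\begin{equation}\label{normconv}
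\|S_nf(x)-f(x)\|_{L_p(\M)}\rightarrow0\quad\mbox{for a.e. }x\in G.
\end{equation}
Weak type $(1,1)$ estimates for individual partial sums of noncommutative Walsh and Vilenkin series were obtained in \cite{JZWZ,HZ}, and the pointwise convergence of their Ces\`aro means in \cite{JLZZ}. None of these results decides whether $S_nf$ converges b.a.u.

In Section 3 we prove our main result, a divergence theorem valid for every Vilenkin system (see Theorem \ref{main}). Let $\M$ be the hyperfinite $\mathrm{II}_1$ factor, and let $\rho\ge0$ be any integrable function on $(0,1)$ which is not square integrable. Then there is a positive $f\in L_1(\n)$, whose distribution is dominated by that of $\rho$, such that
\begin{equation}\label{div}
\limsup_{n\rightarrow\infty}\|e\,(S_nf)\,e\|_\infty=\infty\quad\mbox{for every non-zero projection }e\in\n.
\end{equation}
Moreover, \eqref{div} holds along a lacunary sequence which does not depend on $\rho$. This is an analogue of Kolmogorov's everywhere divergent series, but it occurs just below $L_2$ instead of near $L_1$. In particular one $f$ may belong to all $L_p(\n)$, $p<2$, and then \eqref{normconv} and \eqref{div} hold at the same time.

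The construction uses a function whose values are rank one projections. Each of $K$ suitably chosen partial sums cuts one row of this projection according to one row of a Hadamard matrix. The $K$ pieces so obtained are almost disjointly supported, and a single projection of large trace cannot make them all small. Two known ideas are involved. One is that Schatten classes fail Pisier's property $(\alpha)$ \cite{Pi}, a property which enters the theory of Walsh multipliers in \cite{CPSW}. The other is the use of flat rank one projections as test functions, as in \cite{HR}.

In Section 4 we show that the divergence theorem cannot be improved, by proving the weak type $(2,2)$ maximal inequality for the Walsh system (see Theorem \ref{L2}). Consequently, for a rearrangement invariant space $E$ on $(0,1)$ and the hyperfinite factor,
\begin{equation}\label{char}
S_nf\rightarrow f\ \mbox{b.a.u. for every } f\in E(\n)\quad\Longleftrightarrow\quad E\subset L_2(0,1).
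\end{equation}
The proof follows the decomposition by size and density of Fefferman \cite{Fe} and Lacey and Thiele \cite{LT}. The selection of trees is replaced by two telescoping sums, in the spirit of Kova\v{c} \cite{Ko}, built from the Fuglede--Kadison determinant.

In Section 5 we find the rate of divergence (see Theorem \ref{rate}). For $1<p<2$ and $f\in L_p(\n)$,
$$S_nf=o\big((\log n)^{1/p-1/2}(\log\log n)^{3/2}\big)\quad\mbox{b.a.u.},$$
while no bound of the form $o((\log n)^{1/p-1/2})$ holds in general.

We stress that our construction depends on the way the Walsh and Vilenkin characters are ordered. It does not decide the corresponding question for trigonometric or Hermite expansions (see Remark \ref{trig}).

\textbf{Notation:} $X\lesssim Y$ means that $X\le CY$ for an absolute constant $C$. In Section 5 the constant may depend on $p$. For a projection $e$ we put $e^\perp=1-e$.

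\section{Preliminaries}
\subsection{Noncommutative $L_p$-spaces}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $\mathcal S_\M$ be the set of its elements with support of finite trace. The space $L_p(\M)$, $1\le p<\infty$, is the completion of $\mathcal S_\M$ for the norm $\|x\|_p=\tau(|x|^p)^{1/p}$. The distribution function of a measurable operator $x$ is
$$\lambda_s(x)=\tau\big(\chi_{(s,\infty)}(|x|)\big),\qquad s>0,$$
and $\|x\|_\infty$ is its operator norm, possibly infinite. If $\tau(1)=1$ and $E\subset L_1(0,1)$ is a rearrangement invariant space, $E(\M)$ consists of those $x$ for which there is $\rho\in E$ with $\lambda_s(x)\le|\{|\rho|>s\}|$ for all $s>0$. See \cite{FK} for these notions.

We write $\RR$ for the hyperfinite $\mathrm{II}_1$ factor with its normalized trace. It is isomorphic to the infinite tensor product of copies of itself. We write $\mathbb M_N$ for the algebra of $N\times N$ matrices and $\mathrm{Tr}$ for its usual trace.

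\subsection{Vilenkin and Walsh expansions}
Let $(m_k)_{k\ge0}$ be integers with $m_k\geq2$, and let $G=\prod_{k\ge0}\Z/m_k\Z$ with its Haar probability measure. Put $M_0=1$, $M_{k+1}=m_kM_k$ and $r_k(x)=\exp(2\pi\sqrt{-1}\,x_k/m_k)$. Every integer $n\ge0$ has a unique expansion $n=\sum_k n_kM_k$ with digits $0\le n_k<m_k$, and the Vilenkin characters are
$$w_n=\prod_{k\geq 0} r_k^{\,n_k}.$$
We call $n$ the index of $w_n$. Multiplying two characters adds the $k$-th digits of their indices modulo $m_k$, without carries. The Walsh--Paley system is the case $m_k=2$ for all $k$.

Let $\n=L_\infty(G)\ot\M$ with the trace $\varphi=\int\otimes\,\tau$. For $f\in L_p(\n)$ put
$$\widehat f(n)=\int_Gf\,\overline{w_n}\,dx,\qquad S_nf=\sum_{0\le n'<n}\widehat f(n')w_{n'}.$$
Let $\n_k$ be the subalgebra of functions depending only on $x_0,\dots,x_{k-1}$, and $\E_k$ the conditional expectation onto it. Then $S_{M_k}=\E_k$.

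\subsection{Maximal inequalities}
We will use Cuculescu's theorem in the following form.
\begin{lem}[\cite{Cuc}]\label{cuc}\rm
Let $f\in L_1(\n)_+$ and $\lambda>0$. There are decreasing projections $q_k\in\n_k$ such that
$$q_k(\E_kf)q_k\le\lambda\quad\mbox{for all }k,\qquad \varphi\Big(\big(\bigwedge_k q_k\big)^\perp\Big)\le\frac{\|f\|_1}{\lambda}.$$
\end{lem}

\begin{defi}\rm
Let $J$ be a set of indices and $1\le p<\infty$. The family $(S_n)_{n\in J}$ is of weak type $(p,p)$ with constant $C$ if for all $f\in L_p(\n)$ and $\lambda>0$ there is a projection $e\in\n$ with
\begin{equation}\label{weak}
\sup_{n\in J}\|e(S_nf)e\|_\infty\le\lambda,\qquad\varphi(e^\perp)\le \Big(\frac{C\|f\|_p}{\lambda}\Big)^p.
\end{equation}
\end{defi}

Call $f$ \emph{elementary} if it depends on finitely many coordinates and takes values in $\mathcal S_\M$. Such functions are dense in $L_p(\n)$.

\begin{rk}\label{reduce}\rm
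Up to an absolute factor in $C$, it suffices to prove \eqref{weak} for positive elementary $f$ and finite $\tau$. Indeed, an elementary $f$ is a linear combination of four positive elementary functions of norm at most $\|f\|_p$. A general $f$ is a sum $\sum_{j\ge1}f_j$ of elementary functions with $\|f_j\|_p\lesssim4^{-j}\|f\|_p$. We apply \eqref{weak} to $f_j$ at the level $2^{-j}\lambda$ and intersect the projections. Finally, an elementary function takes its values in $c\M c$ for some projection $c$ of finite trace, and we may add $c^\perp$ to a projection constructed in this corner.
\end{rk}

\subsection{Almost uniform convergence}
\begin{defi}\rm
A sequence $(x_n)$ of measurable operators affiliated with $\n$ converges \emph{bilaterally almost uniformly} (b.a.u.) to $x$ if for every $\varepsilon>0$ there is a projection $e\in\n$ with $\varphi(e^\perp)<\varepsilon$ and $\|e(x_n-x)e\|_\infty\rightarrow0$.
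\end{defi}

By decreasing $e$ slightly we may also assume that $exe$ is bounded. Hence a sequence satisfying \eqref{div} has no b.a.u. limit.

\section{Divergence below $L_2$}
In this section $G$ is an arbitrary Vilenkin group, and no bound on $(m_k)$ is assumed. We prove the following theorem.

\begin{thm}\label{main}\rm
Let $\M=\RR$. There is a sequence of integers $(\nu_t)_{t\ge1}$, depending only on $G$ and satisfying $\nu_{t+1}\ge\frac32\nu_t$, with the following property. For every non-negative $\rho\in L_1(0,1)\setminus L_2(0,1)$ there is $f\in L_1(\n)_+$ such that
\begin{enumerate}[(i)]
\item $\lambda_s(f)\le|\{\rho>s\}|$ for all $s>0$;
\item for every non-zero projection $e\in\n$,
$$\limsup_{t\rightarrow\infty}\|e(S_{\nu_t}f)e\|_\infty=\infty.$$
\end{enumerate}
\end{thm}

Taking $\rho(u)=u^{-1/2}$, we get a positive $f\in L_{2,\infty}(\n)\subset\bigcap_{p<2}L_p(\n)$ whose partial sums do not converge b.a.u.

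\subsection{The basic block}
Fix $i\ge1$ and put $K=K_i=4^i$. Let $(h_{lk})_{0\le l,k<K}$ be the Sylvester--Hadamard matrix of order $K$. Its entries are $\pm1$, its rows are orthogonal, and every row has at least $K/2$ entries equal to $1$. For $0\le l<K$ define
\begin{equation}\label{nil}
n(i,l)=M_{3K+l}+\sum_{k:\,h_{lk}=1}(m_{K+k}-1)M_{K+k},\qquad \Delta_{i,l}=S_{n(i,l)}-S_{M_{3K+l}}.
\end{equation}
The sum over $k$ is smaller than $M_{2K}\le M_{3K+l}/16$. Thus $n(i,l)$ lies between $M_{3K+l}$ and $\frac{17}{16}M_{3K+l}$. Distinct pairs $(i,l)$ give distinct values of $3K_i+l$, and $M_{k+1}\ge 2M_k$. Hence the integers $n(i,l)$, arranged in increasing order, form a sequence $(\nu_t)$ with $\nu_{t+1}\ge\frac32\nu_t$. This is the sequence in Theorem \ref{main}.

Let $\xi_0,\dots,\xi_{K-1},\eta_0,\dots,\eta_{K-1}$ be an orthonormal basis of $\C^{2K}$, viewed as column vectors. Put
$$v=\frac1{\sqrt{2K}}\Big(\sum_{l}w_{n(i,l)}\,\xi_l+\sum_k\overline{r_{K+k}}\,\eta_k\Big),\qquad P_i=vv^*.$$
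Then $P_i(x)$ is a rank one projection in $\mathbb M_{2K}$ for every $x\in G$.

\begin{lem}\label{block}\rm
The following assertions hold.
\begin{enumerate}[(i)]
\item $\Delta_{i,l}P_{i'}=0$ whenever $i'\ne i$.
\item $\|\Delta_{i,l}P_i\|_\infty\le1/(2\sqrt K)$.
\item There are functions $U_{i,l}:G\rightarrow\mathbb M_{2K}$, $0\le l<K$, whose values are rank one partial isometries, such that $U_{i,l}U_{i,l'}^*=U_{i,l}^*U_{i,l'}=0$ for $l\ne l'$ and
$$\mathrm{Tr}\big(\Delta_{i,l}P_i(x)\,U_{i,l}(x)\big)\ge\frac1{4\sqrt K}\quad\mbox{for all }x\in G.$$
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\Delta_{i,l}$ keeps exactly the characters whose index lies in the window $W=[M_{3K+l},n(i,l))$. Call the positions $\geq 2K$ \emph{high}. An integer in $W$ has exactly one non-zero high digit, and it is at position $3K+l$.

Each entry of $P_{i'}$ is a multiple of one character, whose index has all its non-zero digits at positions in $[4^{i'},4^{i'+1})$. Since $3K+l\in[4^i,4^{i+1})$, this proves (i).

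Consider now the entries of $P_i$. The indices of the entries $(\eta_k,\eta_{k'})$ and $(\xi_{l'},\xi_{l'})$ have no non-zero high digit. Those of the entries $(\xi_{l'},\xi_{l''})$ with $l'\ne l''$ have two. Those of the entries $(\xi_{l'},\eta_k)$ and $(\eta_k,\xi_{l'})$ have one, at position $3K+l'$. So only the entries $(\xi_l,\eta_k)$ and $(\eta_k,\xi_l)$ can survive.

The entry $(\xi_l,\eta_k)$ equals $(2K)^{-1}w_{n(i,l)}r_{K+k}$. Its index is obtained from $n(i,l)$ by adding $1$ to the digit at position $K+k$, modulo $m_{K+k}$. If $h_{lk}=1$, this digit passes from $m_{K+k}-1$ to $0$, and the index lies in $W$. If $h_{lk}=-1$, it passes from $0$ to $1$, and the index exceeds $n(i,l)$. Therefore
\begin{equation}\label{row}
\Delta_{i,l}P_i=\frac1{2K}\Big(w_{n(i,l)}\sum_{k:\,h_{lk}=1}r_{K+k}\,\xi_l\eta_k^*+z_l\xi_l^*\Big),
\end{equation}
where $z_l(x)$ is a combination of the $\eta_k$ with coefficients of modulus $0$ or $1$. The two terms in the bracket are the two off-diagonal corners of a block matrix, and each has norm at most $\sqrt K$. This gives (ii).

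Finally, put
$$u_l=\frac1{\sqrt K}\sum_kh_{lk}\,\overline{r_{K+k}}\,\eta_k,\qquad U_{i,l}=\overline{w_{n(i,l)}}\,u_l\xi_l^*.$$
The vectors $u_l(x)$ are orthonormal, because the rows of $(h_{lk})$ are orthogonal. This gives the orthogonality relations in (iii). By \eqref{row},
$$\mathrm{Tr}\big((\Delta_{i,l}P_i)U_{i,l}\big)=\frac{\#\{k:h_{lk}=1\}}{2K\sqrt K}\ge\frac1{4\sqrt K}.\qedhere$$
\end{proof}

\subsection{Testing against a projection}
Let $I$ be a finite set of positive integers, and let $\theta_i>0$ $(i\in I)$ have sum $1$. Suppose that $\M=\M'\ot\M''$, with normalized traces on both factors. Suppose also that $\M''$ contains $\bigoplus_{i\in I}\mathbb M_{2K_i}$, the unit of the $i$-th summand having trace $\theta_i$. Such an inclusion always exists when $\M''=\RR$. We regard $P_i$ and $U_{i,l}$ as elements of $L_\infty(G)\ot\M''\subset\n$, and set
\begin{equation}\label{F}
F=\sum_{i\in I}2^iP_i.
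\end{equation}
The $P_i$ are mutually orthogonal projections, with $\varphi(P_i)=\theta_i/(2K_i)$.

\begin{lem}\label{test}\rm
For every projection $e\in\n$ and every $y\in L_\infty(G)\ot\M'$ with $0\le y\le1$,
$$\max_{i\in I,\ 0\le l<K_i}\|e(\Delta_{i,l}F)e\|_\infty\ge\frac14\varphi(y^2)-2\|e-y\|_2.$$
\end{lem}

\begin{proof}
Write $\alpha=(i,l)$ and $D_\alpha=\Delta_\alpha F=\sqrt{K_i}\,\Delta_{i,l}P_i$. By Lemma \ref{block}, for all $x\in G$,
\begin{equation}\label{three}
\|D_\alpha\|_\infty\le\frac12,\qquad\sum_\alpha\|U_\alpha\|_1=\frac12,\qquad\sum_\alpha\tau\big(D_\alpha(x)U_\alpha(x)\big)\ge\sum_{i\in I}\frac{\theta_i}{2K_i}\cdot\frac{K_i}4=\frac18.
\end{equation}
Define $\Phi(z)=\sum_\alpha D_\alpha zU_\alpha$ for $z\in\n$. The $U_\alpha$ have mutually orthogonal initial projections, so the terms of this sum are orthogonal in $L_2(\n)$. They also have mutually orthogonal final projections, so
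$$\|\Phi(z)\|_2^2\le\frac14\sum_\alpha\|zU_\alpha\|_2^2\le\frac14\|z\|_2^2.$$
Since $\|e\|_2\le 1$ and $\|y\|_2\le1$, it follows that
$$\big|\varphi(e\Phi(e))-\varphi(y\Phi(y))\big|\le\big|\varphi((e-y)\Phi(e))\big|+\big|\varphi(y\Phi(e-y))\big|\le\|e-y\|_2.$$
The operators $y(x)$ and $D_\alpha(x),U_\alpha(x)$ lie in different tensor factors. Hence, by \eqref{three},
$$\varphi(y\Phi(y))=\int_G\tau\big(y(x)^2\big)\sum_\alpha\tau\big(D_\alpha(x)U_\alpha(x)\big)\,dx\ge\frac18\varphi(y^2).$$
On the other hand,
$$|\varphi(e\Phi(e))|\le\sum_\alpha\|eD_\alpha e\|_\infty\|U_\alpha\|_1\le\frac12\max_\alpha\|eD_\alpha e\|_\infty.$$
These three estimates prove the lemma.
\end{proof}

We now place infinitely many such functions in independent tensor factors. Write $\M=\RR=\overline{\bigotimes}_{j\ge1}\RR_j$, where each $\RR_j$ is a copy of $\RR$. Let $I_1,I_2,\dots$ be finite sets of positive integers with $\max I_j<\min I_{j+1}$, each carrying weights $\theta_i>0$ of sum $1$. Let $F_j\in L_\infty(G)\ot\RR_j$ be the function \eqref{F} associated with $I_j$.

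\begin{prop}\label{sum}\rm
Let $\beta_j>0$ tend to infinity, and assume that $f=\sum_j\beta_jF_j$ converges in $L_1(\n)$. Then for every non-zero projection $e\in\n$,
$$\liminf_{j\rightarrow\infty}\ \frac1{\beta_j}\max_{i\in I_j,\ 0\le l<K_i}\|e(S_{n(i,l)}f)e\|_\infty>0.$$
\end{prop}

\begin{proof}
By Lemma \ref{cuc} there are $\lambda>0$ and a projection $q$ with $\varphi(q^\perp)<\varphi(e)$ and $\|q(\E_kf)q\|_\infty\le\lambda$ for all $k$. Then $e'=e\wedge q$ is non-zero. For $i\in I_j$, Lemma \ref{block} (i) gives $\Delta_{i,l}f=\beta_j\Delta_{i,l}F_j$. Since $S_{M_k}=\E_k$, we get
$$\|e(S_{n(i,l)}f)e\|_\infty\ge\|e'(S_{n(i,l)}f)e'\|_\infty\ge\beta_j\|e'(\Delta_{i,l}F_j)e'\|_\infty-\lambda.$$
Let $y_j$ be the conditional expectation of $e'$ onto $L_\infty(G)\ot\RR_1\ot\cdots\ot\RR_{j-1}$. By martingale convergence, $\|e'-y_j\|_2\rightarrow0$, and so $\varphi(y_j^2)\rightarrow\varphi(e')$. We apply Lemma \ref{test} with $\M''=\RR_j$ and $y=y_j$. It shows that the lower limit in the statement is at least $\varphi(e')/4$.
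\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
For $i,j\ge1$ put
$$\mu_{j,i}=\big|\{4^j2^i<\rho\le4^j2^{i+1}\}\big|.$$
As $\rho\notin L_2(0,1)$, we have $\sum_i4^i\mu_{j,i}=\infty$ for each $j$. We can therefore choose, by induction on $j$, finite sets $I_j$ with $\max I_j<\min I_{j+1}$ and weights $\theta_i$ such that
$$0<\theta_i\le2^{1-j}4^i\mu_{j,i}\quad(i\in I_j),\qquad\sum_{i\in I_j}\theta_i=1.$$
Let $f_j=4^jF_j$. For $s>0$,
$$\lambda_s(f_j)=\sum_{i\in I_j,\ 4^j2^i>s}\frac{\theta_i}{2\cdot4^i}\le2^{-j}\sum_{i:\ 4^j2^i>s}\mu_{j,i}\le2^{-j}|\{\rho>s\}|.$$
In particular $\|f_j\|_1\le\|\rho\|_1$, so that
$$f=\sum_{j\ge1}2^{-j}f_j=\sum_{j\ge1}2^jF_j$$
converges in $L_1(\n)$. Assertion (ii) follows from Proposition \ref{sum} with $\beta_j=2^j$.

To prove (i), put $e_s=\bigwedge_j\chi_{[0,s]}(f_j)$. Then $e_sfe_s\le s$, and so $e_s\wedge\chi_{(s,\infty)}(f)=0$. Hence
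$$\lambda_s(f)\le\varphi(e_s^\perp)\le\sum_j\lambda_s(f_j)\le|\{\rho>s\}|.\qedhere$$
\end{proof}

\begin{rk}\label{trig}\rm
The essential point is \eqref{row}. Multiplication by the same character $r_{K+k}$ lowers the index of some characters and raises the index of others, and we are free to prescribe which. The order of $\Z$ is translation invariant, so for trigonometric characters the sets of surviving columns in the different rows would be nested. No Hadamard pattern can arise in this way. Thus the construction gives no information on trigonometric series, nor on the Hermite expansions of \cite{X}.
\end{rk}

\section{Convergence in $L_2$}
From now on we work with the Walsh--Paley system. The aim of this section is to show that Theorem \ref{main} is optimal.

\begin{thm}\label{L2}\rm
\begin{enumerate}[(i)]
\item For every semifinite $\M$, the family $(S_n)_{n\ge0}$ is of weak type $(2,2)$ with an absolute constant.
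\item For every $f\in L_2(\n)$, $S_nf\rightarrow f$ b.a.u.
\item Let $\M=\RR$, and let $E\subset L_1(0,1)$ be a rearrangement invariant space. Then $S_nf$ converges b.a.u. for every $f\in E(\n)$ if and only if $E\subset L_2(0,1)$.
\end{enumerate}
\end{thm}

In view of Remark \ref{reduce}, we assume in the next two subsections that $\tau$ is finite and that $f$ is elementary and selfadjoint. We fix an integer $L\ge1$ and consider the indices $0\le n<2^L$.

\subsection{Linearization}
The first lemma reduces a maximal inequality to an estimate on a bilinear form. It is a variant of Cuculescu's construction, and is proved in the Appendix.

\begin{lem}\label{greedy}\rm
Let $(x_n)_{0\le n<2^L}$ be selfadjoint elements of $\n$, let $q\in\n$ be a projection, and let $B,C>0$. Assume that for all mutually orthogonal projections $g_n\le q$,
$$\Big|\sum_n\varphi(x_ng_n)\Big|\le C\Big(B+\sum_n\varphi(g_n)\Big).$$
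Then there is a projection $e\le q$ with $\varphi(q-e)\le2B$ and $\|ex_ne\|_\infty\le2C$ for all $n$.
\end{lem}

For $0\le k\le L$, let $\D_k$ be the set of intervals of integers $\omega=[m,m+2^k)\subset[0,2^L)$ with $m$ divisible by $2^k$. For such an $\omega$ put
$$w_\omega=w_m,\qquad f_\omega=\E_k(w_\omega f).$$
Then $f_\omega$ is selfadjoint and $\sum_{n\in\omega}\widehat f(n)w_n=w_\omega f_\omega$. In particular,
\begin{equation}\label{bessel}
\sum_{\omega\in\D_k}\|f_\omega\|_2^2\le\|f\|_2^2.
\end{equation}
An interval $\omega\in\D_{k+1}$ has a left half $\omega_-$ and a right half $\omega_+$ in $\D_k$, and
\begin{equation}\label{halves}
w_{\omega_-}=w_\omega,\qquad w_{\omega_+}=r_kw_\omega,\qquad f_\omega=f_{\omega_-}+r_kf_{\omega_+}.
\end{equation}
Below, $\sum_\omega$ denotes a sum over all $\omega\in\D_{k+1}$ and all $0\le k<L$. The interval $[0,n)$ is the disjoint union of those $\omega_-$ for which $n\in\omega_+$. Hence
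\begin{equation}\label{Sn}
S_nf=\sum_{\omega:\ n\in\omega_+}w_\omega f_{\omega_-},
\end{equation}
and this sum has at most $L$ terms.

Let $q_0\ge\dots\ge q_L$ be projections with $q_k\in\n_k$, and let $g_n\le q_L$ be mutually orthogonal projections. Put
$$\gamma=\sum_n\varphi(g_n),\qquad g_\omega=\sum_{n\in\omega}g_n,\qquad d_\omega=\E_kg_\omega\quad(\omega\in\D_k).$$
Thus $0\le d_\omega\le q_k$. For $\omega\in\D_{k+1}$ define the selfadjoint operators
$$a_\omega=q_kf_{\omega_-}q_k,\qquad b_\omega=\E_k(w_\omega g_{\omega_+}).$$
We have $b_\omega=q_kb_\omega q_k$ and $-d_{\omega_+}\le b_\omega\le d_{\omega_+}$. By \eqref{Sn},
\begin{equation}\label{form}
\sum_n\varphi\big((S_nf)g_n\big)=\sum_\omega\varphi(a_\omega b_\omega).
\end{equation}

\subsection{Two telescoping estimates}
For $A\in\n_+$ put
$$\ell(A)=\varphi\big(\log(1+A)\big),\qquad\widetilde A=A(1+A)^{-1}.$$
Then $0\le\ell(A)\le\varphi(A)$, and $A\mapsto\widetilde A$ is operator monotone. The following properties are proved in the Appendix.

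\begin{lem}\label{logdet}\rm
Let $A,B\in\n_+$.
\begin{enumerate}[(i)]
\item $\ell(A+B)\le\ell(A)+\ell(B)-\varphi(\widetilde A\widetilde B)$. In particular, $\ell$ is subadditive.
\item $\ell(qAq)\le\ell(A)$ for every projection $q$.
\item Assume that $A\le Z$ with $Z\in\n_k$. Put $H=A-\E_kA$ and $R=(1+Z)^{-1}$. Then
$$\ell(A)\le\ell(\E_kA)-\tfrac12\varphi(RHRH).$$
In particular, $\ell(A)\le\ell(\E_kA)$ for every $A\in\n_+$.
\end{enumerate}
\end{lem}

The first estimate counts the intervals on which both $a_\omega$ and $d_{\omega_+}$ are large.

\begin{lem}\label{count}\rm
For every $\delta>0$,
$$\sum_\omega\varphi\Big(\frac{a_\omega^2}{\delta+a_\omega^2}\cdot\frac{d_{\omega_+}}{\delta+d_{\omega_+}}\Big)\le\frac{\|f\|_2^2+\gamma}{\delta}.$$
\end{lem}

\begin{proof}
For $\omega\in\D_k$ put $A_\omega=\delta^{-1}(q_kf_\omega^2q_k+d_\omega)$. Now let $\omega\in\D_{k+1}$, and set $Y=\delta^{-1}(q_kf_\omega^2q_k+d_\omega)$. Since $d_\omega\le q_{k+1}\le q_k$, we have $A_\omega=q_{k+1}Yq_{k+1}$. By \eqref{halves}, $\E_k(f_\omega^2)=f_{\omega_-}^2+f_{\omega_+}^2$. Also $\E_kd_\omega=d_{\omega_-}+d_{\omega_+}$. So $\E_kY=A_{\omega_-}+A_{\omega_+}$, and Lemma \ref{logdet} gives
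$$\ell(A_\omega)\le\ell(Y)\le\ell(A_{\omega_-}+A_{\omega_+})\le\ell(A_{\omega_-})+\ell(A_{\omega_+})-\varphi\big(\widetilde{A}_{\omega_-}\widetilde{A}_{\omega_+}\big).$$
Summing over $\omega$ and using \eqref{bessel}, we obtain
$$\sum_\omega\varphi\big(\widetilde{A}_{\omega_-}\widetilde{A}_{\omega_+}\big)\le\sum_{\omega\in\D_0}\ell(A_\omega)\le\frac{\|f\|_2^2+\gamma}{\delta}.$$
It remains to note that $A_{\omega_-}\ge a_\omega^2/\delta$ and $A_{\omega_+}\ge d_{\omega_+}/\delta$, and to use operator monotonicity.
\end{proof}

The second estimate exploits the cancellation in $b_\omega$. It does not involve $f$.

\begin{lem}\label{fisher}\rm
Let $\delta>0$ and $\pi_\omega=\chi_{[0,\delta]}(d_{\omega_+})$. Then
$$\sum_\omega\|\pi_\omega b_\omega\pi_\omega\|_2^2\le50\,\delta\gamma.$$
\end{lem}

\begin{proof}
For $\omega\in\D_k$ and $\epsilon=\pm1$ put
$$X_\omega^\epsilon=\delta^{-1}\E_k\big((1+\epsilon w_\omega)g_\omega\big)\ge0,\qquad V_\omega=\frac12\sum_{\epsilon}\ell(X_\omega^\epsilon).$$
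Let $\omega\in\D_{k+1}$, and define
$$Y_\pm^\epsilon=\delta^{-1}\E_{k+1}\big((1+\epsilon w_{\omega_\pm})g_{\omega_\pm}\big),\qquad\mbox{so that}\quad\E_kY_\pm^\epsilon=X_{\omega_\pm}^\epsilon.$$
By \eqref{halves}, $X_\omega^\epsilon$ equals $Y_-^\epsilon+Y_+^\epsilon$ on the set $\{r_k=1\}$, and $Y_-^\epsilon+Y_+^{-\epsilon}$ on the set $\{r_k=-1\}$. We apply subadditivity on each of these sets and sum over $\epsilon$. This gives
\begin{equation}\label{V1}
V_\omega\le\frac12\sum_\epsilon\ell(Y_-^\epsilon)+\frac12\sum_\epsilon\ell(Y_+^\epsilon)\le V_{\omega_-}+\frac12\sum_\epsilon\ell(Y_+^\epsilon).
\end{equation}

Since $\E_{k+1}z\le2\E_kz$ for $z\ge0$, we have $Y_+^\epsilon\le4d_{\omega_+}/\delta$. Moreover, $\E_{k+1}z-\E_kz=r_k\E_k(r_kz)$ for every $z$. Hence
$$Y_+^\epsilon-X_{\omega_+}^\epsilon=\delta^{-1}r_k(c+\epsilon b_\omega),\qquad\mbox{where } c=\E_k(r_kg_{\omega_+}).$$
We apply Lemma \ref{logdet} (iii) with $R=(1+4d_{\omega_+}/\delta)^{-1}$ and average over $\epsilon$. The mixed terms in $c$ and $b_\omega$ cancel, and $\varphi(RcRc)\ge0$. Since $R\ge\pi_\omega/5$, we find
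\begin{equation}\label{V2}
\frac12\sum_\epsilon\ell(Y_+^\epsilon)\le V_{\omega_+}-\frac{\varphi(Rb_\omega Rb_\omega)}{2\delta^2}\le V_{\omega_+}-\frac{\|\pi_\omega b_\omega\pi_\omega\|_2^2}{50\,\delta^2}.
\end{equation}
Combining \eqref{V1} and \eqref{V2} and summing over $\omega$, we get
$$\frac1{50\,\delta^2}\sum_\omega\|\pi_\omega b_\omega\pi_\omega\|_2^2\le\sum_{\omega\in\D_0}V_\omega\le\frac\gamma\delta.\qedhere$$
\end{proof}

For $j\ge0$ we will use the notation
$$\pi_{\omega,j}=\chi_{[0,4^{-j}]}(d_{\omega_+}),\qquad\sigma_{\omega,j}=\pi_{\omega,j}-\pi_{\omega,j+1},\qquad b_{\omega,j}=\pi_{\omega,j}b_\omega\pi_{\omega,j}.$$
Thus $b_{\omega,0}=b_\omega$, and Lemma \ref{fisher} reads
\begin{equation}\label{bj}
\sum_\omega\|b_{\omega,j}\|_2^2\lesssim4^{-j}\gamma.
\end{equation}
Since $b_{\omega,j}-b_{\omega,j+1}=\sigma_{\omega,j}b_{\omega,j}+\pi_{\omega,j+1}b_{\omega,j}\sigma_{\omega,j}$, every selfadjoint $z\in\n$ satisfies
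\begin{equation}\label{cs}
\big|\varphi\big(z(b_{\omega,j}-b_{\omega,j+1})\big)\big|\le2\|z\sigma_{\omega,j}\|_2\|b_{\omega,j}\|_2.
\end{equation}

\subsection{Proof of Theorem \ref{L2}}
\begin{proof}[Proof of Theorem \ref{L2}]
(i) Let $\tau$ be finite and $f$ elementary and selfadjoint. Choose $L$ so large that $S_nf=f$ for $n\ge2^L-1$. Let $(q_k)$ be the projections of Lemma \ref{cuc} for $f^2$ and $\lambda=1$. Then $\varphi(q_L^\perp)\le\|f\|_2^2$. For $\omega\in\D_{k+1}$, the Kadison--Schwarz inequality gives
$$a_\omega^2\le q_kf_{\omega_-}^2q_k\le q_k\E_k(f^2)q_k\le1.$$
We claim that, for all mutually orthogonal projections $g_n\le q_L$,
\begin{equation}\label{claim}
\sum_\omega|\varphi(a_\omega b_\omega)|\lesssim\|f\|_2^2+\gamma=:\Gamma.
\end{equation}

Put $a_{\omega,j}=a_\omega\chi_{[0,2^{-j}]}(|a_\omega|)$. Then $a_{\omega,0}=a_\omega$ and $\|a_{\omega,j}\|_\infty\rightarrow0$ as $j\to\infty$. Hence
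$$\varphi(a_\omega b_\omega)=\sum_{j\ge0}\varphi\big(a_{\omega,j}(b_{\omega,j}-b_{\omega,j+1})\big)+\sum_{j\ge0}\varphi\big((a_{\omega,j}-a_{\omega,j+1})b_{\omega,j+1}\big)=:\sum_{j\ge0}I_{\omega,j}+\sum_{j\ge0}II_{\omega,j}.$$
Fix $j$, and write
$$\delta=4^{-j},\qquad s_\omega=\frac{a_\omega^2}{\delta+a_\omega^2},\qquad t_\omega=\frac{d_{\omega_+}}{\delta+d_{\omega_+}}.$$
By Lemma \ref{count}, $\sum_\omega\varphi(s_\omega t_\omega)\le\Gamma/\delta$. By functional calculus,
$$a_{\omega,j}^2\le2\delta s_\omega,\qquad|a_{\omega,j}-a_{\omega,j+1}|\le5\cdot2^{-j}s_\omega,\qquad\sigma_{\omega,j}\le5t_\omega,\qquad d_{\omega_+}\pi_{\omega,j+1}\le2\delta t_\omega.$$
The first and third of these inequalities give
$$\sum_\omega\|a_{\omega,j}\sigma_{\omega,j}\|_2^2\le10\,\delta\sum_\omega\varphi(s_\omega t_\omega)\le10\,\Gamma.$$
So \eqref{cs}, \eqref{bj} and the Cauchy--Schwarz inequality yield $\sum_\omega|I_{\omega,j}|\lesssim2^{-j}\Gamma$.

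Next, $\pm b_{\omega,j+1}\le d_{\omega_+}\pi_{\omega,j+1}$. We split $a_{\omega,j}-a_{\omega,j+1}$ into its positive and negative parts and use the second and fourth inequalities. This gives
$$\sum_\omega|II_{\omega,j}|\le\sum_\omega\varphi\big(|a_{\omega,j}-a_{\omega,j+1}|\,d_{\omega_+}\pi_{\omega,j+1}\big)\le10\cdot2^{-j}\delta\sum_\omega\varphi(s_\omega t_\omega)\le10\cdot2^{-j}\Gamma.$$
Summing over $j$ proves \eqref{claim}.

By \eqref{form}, \eqref{claim} and Lemma \ref{greedy}, there is a projection $e$ with
\begin{equation}\label{L2norm}
\varphi(e^\perp)\le3\|f\|_2^2,\qquad\sup_n\|e(S_nf)e\|_\infty\lesssim1.
\end{equation}
Homogeneity and Remark \ref{reduce} complete the proof of (i).

(ii) Write $f=\sum_{j\ge0}f_j$ with $f_j$ elementary and $\|f_j\|_2\le4^{-j}$ for $j\ge1$. By (i), there are projections $e_j$ $(j\geq 1)$ with $\varphi(e_j^\perp)\lesssim4^{-j}$ and $\sup_n\|e_j(S_nf_j)e_j\|_\infty\le2^{-j}$. As $S_nf_j=f_j$ for large $n$, also $\|e_jf_je_j\|_\infty\le2^{-j}$. Put $e=\bigwedge_{j\ge j_0}e_j$, so that $\varphi(e^\perp)\lesssim4^{-j_0}$. For every $j_1\ge j_0$ and all large $n$,
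$$\|e(S_nf-f)e\|_\infty\le\sum_{j>j_1}\|e(S_nf_j-f_j)e\|_\infty\le2^{1-j_1}.$$
This proves (ii).

(iii) If $E\subset L_2(0,1)$, then $E(\n)\subset L_2(\n)$ and (ii) applies. Otherwise $E$ contains a non-negative function $\rho\notin L_2(0,1)$, and the function $f$ of Theorem \ref{main} belongs to $E(\n)$.
\end{proof}

\section{The rate of divergence}
In this section we measure how fast the Walsh series of an $L_p$ function can diverge when $1<p<2$. Let $C_p(L)$ be the least constant with which $(S_n)_{n<2^L}$ is of weak type $(p,p)$ for every semifinite $\M$. For scalar functions the corresponding constant is bounded in $L$.

\begin{thm}\label{rate}\rm
Let $1<p<2$.
\begin{enumerate}[(i)]
\item For $L\ge16$,
$$L^{1/p-1/2}\lesssim C_p(L)\lesssim(L\log L)^{1/p-1/2}.$$
\item For every semifinite $\M$ and every $f\in L_p(\n)$,
$$\frac{S_nf}{(\log n)^{1/p-1/2}(\log\log n)^{3/2}}\rightarrow0\quad\mbox{b.a.u.}$$
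\item Let $\M=\RR$, and let $(\varepsilon_n)$ be positive numbers tending to $0$. There is $f\in L_p(\n)_+$ such that for every non-zero projection $e\in\n$,
$$\limsup_{n\rightarrow\infty}\frac{\|e(S_nf)e\|_\infty}{\varepsilon_n(\log n)^{1/p-1/2}}=\infty.$$
\end{enumerate}
\end{thm}

The upper bound rests on the following two estimates in $L_1$. The first is immediate. The second gains a square root for functions whose height is not too large.

\begin{lem}\label{L1}\rm
Let $\tau$ be finite and let $f$ be positive and elementary.
\begin{enumerate}[(i)]
\item There is a projection $e$ with $\varphi(e^\perp)\le\|f\|_1$ and $\max_{n<2^L}\|e(S_nf)e\|_\infty\le L$.
\item If $f\le h$ for a number $h\ge2$, there is a projection $e$ with
$$\varphi(e^\perp)\le3\|f\|_1,\qquad\max_{n<2^L}\|e(S_nf)e\|_\infty\lesssim(L\log h)^{1/2}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $(q_k)$ be the projections of Lemma \ref{cuc} for $f$ and $\lambda=1$, so that $\varphi(q_L^\perp)\le\|f\|_1$. For $\omega\in\D_{k+1}$ we have $-\E_kf\le f_{\omega_-}\le\E_kf$, and hence $\|a_\omega\|_\infty\le1$. Now (i) follows from \eqref{Sn}, with $e=q_L$.

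To prove (ii), let $g_n\le q_L$ be mutually orthogonal projections, and let $J=\lceil\log_4h\rceil$. We decompose
$$b_\omega=\sum_{0\le j<J}(b_{\omega,j}-b_{\omega,j+1})+b_{\omega,J}.$$
By functional calculus, $\sum_j4^{-j}\sigma_{\omega,j}\le4d_{\omega_+}$. Also $\sum_\omega\varphi(d_{\omega_+})\le L\gamma$, since each level $k$ contributes at most $\gamma$. Using \eqref{cs}, the bound $\|a_\omega\|_\infty\le1$ and \eqref{bj}, we obtain
\begin{align*}
\sum_\omega\sum_{j<J}\big|\varphi\big(a_\omega(b_{\omega,j}-b_{\omega,j+1})\big)\big|
&\le2\Big(\sum_\omega\sum_{j<J}4^{-j}\varphi(\sigma_{\omega,j})\Big)^{1/2}\Big(\sum_\omega\sum_{j<J}4^{j}\|b_{\omega,j}\|_2^2\Big)^{1/2}\\
&\lesssim(LJ)^{1/2}\gamma.
\end{align*}
For the remaining term, \eqref{bessel} gives $\sum_\omega\|a_\omega\|_2^2\le L\|f\|_2^2\le Lh\|f\|_1$. Since $4^{-J}h\le1$, \eqref{bj} yields
$$\sum_\omega|\varphi(a_\omega b_{\omega,J})|\lesssim\big(Lh\|f\|_1\big)^{1/2}\big(4^{-J}\gamma\big)^{1/2}\le L^{1/2}(\|f\|_1+\gamma).$$
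Thus the form \eqref{form} is bounded by a constant times $(L\log h)^{1/2}(\|f\|_1+\gamma)$. Lemma \ref{greedy} now gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
(i) We begin with the upper bound. By Remark \ref{reduce}, we may take $\tau$ finite and $f$ positive and elementary. Put
$$h_0=(L\log L)^{1/2},\qquad h_1=L^{1/(p-1)},$$
so that $1\le h_0\le L\le h_1$. Split $f$ into the positive elementary functions
$$f_0=f\chi_{[0,h_0]}(f),\qquad f_1=f\chi_{(h_0,h_1]}(f),\qquad f_2=f\chi_{(h_1,\infty)}(f).$$
We apply \eqref{L2norm} to $f_0$, Lemma \ref{L1} (ii) to $h_0f_1$, and Lemma \ref{L1} (i) to $Lf_2$. In the second application $h=h_0h_1$, so that $\log h\lesssim\log L$. The intersection $e$ of the three projections satisfies $\max_{n<2^L}\|e(S_nf)e\|_\infty\lesssim1$, and
$$\varphi(e^\perp)\le3\|f_0\|_2^2+3h_0\|f_1\|_1+L\|f_2\|_1\le\big(6h_0^{2-p}+Lh_1^{1-p}\big)\|f\|_p^p\le7h_0^{2-p}\|f\|_p^p.$$
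By homogeneity, $C_p(L)\lesssim h_0^{2/p-1}=(L\log L)^{1/p-1/2}$.

For the lower bound, choose $K=4^i$ with $4K\le L<16K$. Take $\M=\mathbb M_{2K}$ with its normalized trace, and $F=2^iP_i$. Then
\begin{equation}\label{Fp}
\|F\|_p=K^{1/2}(2K)^{-1/p}\le K^{1/2-1/p}.
\end{equation}
Let $e$ be a projection with $\varphi(e^\perp)\le1/256$. Lemma \ref{test} with $\M'=\C$ and $y=1$ gives $\max_l\|e(\Delta_{i,l}F)e\|_\infty\ge1/8$. All the indices in \eqref{nil} are smaller than $2^{4K}\le 2^L$, so $\max_{n<2^L}\|e(S_nF)e\|_\infty\ge1/16$. Applying \eqref{weak} with $\lambda=1/17$, we conclude that $C_p(L)\|F\|_p\gtrsim1$. By \eqref{Fp}, this is the lower bound.

(ii) Fix $0<\kappa<2-2/p$. For $i\ge4$, apply (i) with $L=2^i$ at the level
$$\lambda_i=2^{i(1/p-1/2)}\,i^{3/2-\kappa}.$$
We get projections $e_i$ such that $\|e_i(S_nf)e_i\|_\infty\le\lambda_i$ for $n<2^{2^i}$, and
$$\varphi(e_i^\perp)\lesssim(2^ii)^{1-p/2}\lambda_i^{-p}\|f\|_p^p=i^{1-2p+\kappa p}\|f\|_p^p.$$
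The right-hand side is summable. Hence $e=\bigwedge_{i\ge i_0}e_i$ has $\varphi(e^\perp)$ as small as we wish when $i_0$ is large. If $2^{2^{i-1}}\le n<2^{2^i}$ with $i\ge i_0$, then
$$\|e(S_nf)e\|_\infty\le\lambda_i\lesssim(\log n)^{1/p-1/2}(\log\log n)^{3/2-\kappa}.$$
This proves (ii).

(iii) Choose $i_1<i_2<\cdots$ growing so fast that
$$\beta_j:=2^{-j}K_{i_j}^{1/p-1/2}\ge j,\qquad\varepsilon_n\le4^{-j}\ \mbox{ for all }\ n\ge2^{3K_{i_j}}.$$
Take $I_j=\{i_j\}$ in Proposition \ref{sum}. By \eqref{Fp}, $\|\beta_jF_j\|_p\le2^{-j}$, so that $f=\sum_j\beta_jF_j$ belongs to $L_p(\n)_+$. Let $e$ be a non-zero projection. By Proposition \ref{sum}, there is $c>0$ such that for every large $j$ some $n\in[2^{3K_{i_j}},2^{4K_{i_j}})$ satisfies $\|e(S_nf)e\|_\infty\ge c\beta_j$. For this $n$, the quotient in (iii) is at least a constant times $c\,2^j$.
\end{proof}

\begin{rk}\rm
The lower bound in (i) uses only matrices of size $2K$. Hence, for functions with values in $\mathbb M_N$ and $1\le p<2$, the weak type $(p,p)$ constant of $(S_n)_{n\ge0}$ is at least a constant times $N^{1/p-1/2}$. We do not know whether the factor $\log L$ in (i) is needed.
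\end{rk}

\section*{Appendix. Proofs of Lemma \ref{greedy} and Lemma \ref{logdet}}
Recall that in both lemmas the trace is finite and all operators are bounded.

\begin{proof}[Proof of Lemma \ref{greedy}]
Put $e_{-1}=q$, and for $0\le n<2^L$ define inductively
$$g_n^\pm=\chi_{(2C,\infty)}(\pm e_{n-1}x_ne_{n-1}),\qquad e_n=e_{n-1}-g_n^+-g_n^-.$$
The projections $g_n^\pm$ are mutually orthogonal and dominated by $q$, and $\|e_nx_ne_n\|_\infty\le2C$. Let $\gamma^\pm=\sum_n\varphi(g_n^\pm)$. By the definition of $g_n^\pm$ and the hypothesis,
$$2C\gamma^\pm\le\pm\sum_n\varphi(x_ng_n^\pm)\le C(B+\gamma^\pm).$$
Hence $\gamma^\pm\le B$, and $e=e_{2^L-1}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{logdet}]
We use three standard facts. First, $\ell$ is increasing on $\n_+$. Second, $\ell(zz^*)=\ell(z^*z)$ for $z\in\n$. Third, by the multiplicativity of the Fuglede--Kadison determinant \cite{FuK},
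$$\varphi\big(\log(XYX)\big)=\varphi(\log Y)+2\varphi(\log X)$$
for positive invertible $X$ and $Y$.

(i) By the third and the second fact,
\begin{align*}
\ell(A+B)-\ell(A)&=\ell\big((1+A)^{-1/2}B(1+A)^{-1/2}\big)=\ell\big(B^{1/2}(1+A)^{-1}B^{1/2}\big)\\
&=\varphi\big(\log(1+B-B^{1/2}\widetilde AB^{1/2})\big)=\ell(B)+\varphi\big(\log(1-\widetilde B^{1/2}\widetilde A\widetilde B^{1/2})\big).
\end{align*}
It remains to use $\log(1-t)\le-t$.

(ii) We have $\ell(qAq)=\ell(A^{1/2}qA^{1/2})\le\ell(A)$.

(iii) For $0\le t\le1$ put
$$u(t)=\ell(\E_kA+tH),\qquad R_t=(1+\E_kA+tH)^{-1}.$$
Then $u'(t)=\varphi(R_tH)$ and $u''(t)=-\varphi(R_tHR_tH)$. Since $R_0\in\n_k$ and $\E_kH=0$, we have $u'(0)=0$. Since $A\le Z$ and $\E_kA\le Z$, we have $R_t\ge R$. As $HR_tH$ and $HRH$ are positive,
$$\varphi(R_tHR_tH)\ge\varphi(RHR_tH)\ge\varphi(RHRH).$$
Taylor's formula gives the asserted inequality. For the last statement, take $Z=\|A\|_\infty1$.
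\end{proof}

\end{document}
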